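\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Int}{\mathsf{Int}}
\newcommand{\Co}{\mathsf{Co}}
\newcommand{\Em}{\mathsf{Em}}
\newcommand{\Ku}{\mathsf{K}_u}
\newcommand{\Su}{\mathsf{S4}_u}
\newcommand{\KBt}{\mathsf{KB}_2}
\newcommand{\rej}{{\sim}}
\newcommand{\at}{{@}}
\newcommand{\E}{\mathsf{E}}

\title{Bilateral bases and the separation of Frege\\ from extended Frege systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Frege system derives formulas by finitely many schematic rules, and an extended Frege system may also introduce abbreviations. Whether abbreviations can shorten proofs more than polynomially is open for classical logic. The exponential lower bounds known for intuitionistic and modal logics do not decide the question for those logics either, since they apply to both kinds of system. In this paper we separate the two unconditionally for several logics in which formulas can be rejected as well as asserted: intuitionistic logic with co-negation or with empirical negation, $\mathsf{K}$ and $\mathsf{S4}$ with the universal modality, and the normal unimodal logic axiomatized by $p\to\Box\Diamond\Diamond p$. Each has theorems with extended Frege proofs of size $\ell^{O(1)}$ whose Frege proofs have size $2^{\Omega(\sqrt{\ell})}$. The lower bound uses a construction resembling bilateral base-extension semantics. A short Frege proof is simulated by an atomic base that records refutations as well as proofs, both of which are preserved by extensions. Since the lines of the proof are formulas, logarithmically many extensions suffice, and the resulting base supports every line while failing to support the conclusion.
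\end{abstract}

\section{Introduction}

On the traditional view a definition is a mere convenience, since whatever is proved with an abbreviation can still be proved after the abbreviation has been unfolded. Cook and Reckhow \cite{CR} asked what the unfolding costs. They distinguished \emph{Frege systems}, which are the usual Hilbert-style calculi, from \emph{extended Frege systems}, in which a new atom may be introduced as a name for a formula. Whether systems of the second kind can have superpolynomially shorter proofs is one of the central open problems of proof complexity \cite{Kra}.

More is known once classical logic is left behind. Hrube\v{s} \cite{Hru1,Hru2,Hru3} proved exponential lower bounds for intuitionistic logic and for modal logics such as $\mathsf{K}$ and $\mathsf{S4}$. Je\v{r}\'abek \cite{Jer1} extended them to logics of infinite branching, and Jalali \cite{Jal} to substructural logics. These arguments bound the number of lines of a proof, so they apply to extended Frege systems too. They separate extended Frege from the stronger substitution Frege systems \cite{Jer1} (see also \cite{Jer2}), but they cannot tell Frege from extended Frege. To the best of our knowledge, no unconditional superpolynomial separation of the latter two has been obtained for any modal or constructive propositional logic.

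The arguments just mentioned are unilateral. They extract from a proof a collection of Horn rules on its subformulas, and count as false whatever those rules fail to derive \cite{BP,Hru3}. Bilateralism \cite{Rum} suggests a different treatment, in which a rejection needs grounds of its own. Barroso-Nascimento and Os\'orio \cite{BO} brought this idea to the base-extension semantics of Sandqvist \cite{San}. Their atomic bases generate both proofs and refutations, both survive when a base is extended, and a deduction is mirrored in a \emph{simulation base} that treats its formulas as atoms. A version in which proofs and refutations exclude each other is developed in \cite{BOP}.

The aim of this paper is to separate Frege from extended Frege systems. We simulate a supposed short proof by a bilateral base, loosely resembling theirs, in which every refutation is backed by many counterexamples, so that it is not lost when further rules are proved. This yields an exponential separation, with no complexity-theoretic assumption, for two constructive logics with a connective of rejection, for two standard logics with the universal modality, and for a normal unimodal logic (Theorem~\ref{thm:separation}). The problem for classical logic is not affected.

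Several ingredients come from elsewhere. The hard formulas are variants of those of Hrube\v{s}. The use of small vertex sets and sunflowers is that of Razborov \cite{Raz} and Alon and Boppana \cite{AB}. The idea of answering successive rounds of queries with decreasing margins goes back to the lower bounds for parallel search of Karp, Upfal and Wigderson \cite{KUW}, and the division of a formula by the size of its subformulas to Spira \cite{Spi}. Je\v{r}\'abek \cite{Jer1} showed that extended Frege is as strong as substitution Frege in extensions of $\mathsf{KB}$, and related the two through bimodal expansions. Our upper bound is a direct argument in the same spirit. The new part is the lower bound, which holds in logics where the same formulas have short extended Frege proofs.

\subsection{Frege and extended Frege systems}

The \emph{size} of a formula is the number of occurrences of atoms and connectives in it. Connectives have at most two arguments, $\bigwedge$ and $\bigvee$ stand for iterated binary connectives, and $[n]=\{1,\dots,n\}$.

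\begin{definition}[Frege proofs]
A \emph{calculus}, or \emph{Frege system}, is a finite set of rules $\phi_1,\dots,\phi_j/\phi$, where rules with $j=0$ are axioms. A \emph{Frege proof} is a sequence of formulas, each obtained from earlier ones by a substitution instance of a rule. Its size is the sum of the sizes of its lines.
\end{definition}

\begin{definition}[Extended Frege proofs]
An \emph{extended Frege proof} may also contain \emph{extension axioms} $q\leftrightarrow\psi$, where the atom $q$ does not occur in $\psi$, in an earlier line or in the last line. Every rule may be applied to them.
\end{definition}

Unfolding the abbreviations turns an extended Frege proof into a Frege proof, so the theorems are the same. Two calculi that derive each other's rules simulate each other with polynomial overhead, with or without extension axioms. Our results are therefore independent of the choice among such axiomatizations.

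\subsection{Syntax and semantics for logics with rejection}

\subsubsection{The calculi}

Let $\Int$ be a usual calculus for intuitionistic logic in the language $\land,\lor,\to,\bot$, with $\neg\phi$ abbreviating $\phi\to\bot$. Let $\mathsf{K}$ be a usual calculus for the least normal modal logic, with $\Diamond=\neg\Box\neg$.

\begin{definition}\label{def:calculi}
We consider the following five calculi.
\begin{enumerate}
\item $\Co$ adds to $\Int$ a connective $\rej$, the axiom $p\lor\rej p$ and the rule $p\lor q\,/\,\rej p\to q$.
\item $\Em$ adds to $\Co$ the axiom $\rej p\to(\rej\rej p\to q)$.
\item $\Ku$ adds to $\mathsf{K}$ an operator $\forall$ with the axioms and rules of $\mathsf{S5}$, and the axiom $\forall p\to\Box p$.
\item $\Su$ adds to $\Ku$ the axioms $\Box p\to p$ and $\Box p\to\Box\Box p$.
\item $\KBt$ adds to $\mathsf{K}$ the axiom $p\to\Box\Diamond\Diamond p$.
\end{enumerate}
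\end{definition}

In $\Co$ the connective $\rej$ is the co-negation of Rauszer's bi-intuitionistic logic \cite{Rau}, studied on its own in \cite{Pri}. In $\Em$ it is empirical negation \cite{DO}, which says that a formula is not assertible at the present state. The operator $\forall$ is the universal modality \cite{GP}, and $\neg\forall\phi$ rejects the claim that $\phi$ holds everywhere. The axiom of $\KBt$ is the Brouwerian axiom with two diamonds in place of one.

\subsubsection{Three-level models}

A single lower bound will serve for all five calculi. It is stated for the language $\M$, which has the classical connectives, the constants $\top$ and $\bot$, and three unary operators $\Box$, $\at$ and $\blacksquare$.

\begin{definition}[Three-level models]
A \emph{three-level model} has as points a root $o$ and the members of two disjoint sets $U$ and $W$. It also has a relation $R\subseteq U\times W$ and an arbitrary valuation. We put $w\le w'$ iff $w=w'$, $w=o$ or $wRw'$. The classical connectives are evaluated pointwise, and:
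\begin{enumerate}
\item $w\vDash\Box\phi$ iff $w'\vDash\phi$ for all $w'\ge w$;
\item $w\vDash\at\phi$ iff $o\vDash\phi$;
\item $w\vDash\blacksquare\phi$ iff $w\vDash\Box\phi$ and $o\vDash\phi$.
\end{enumerate}
A rule is \emph{valid} if, in every three-level model in which its premises hold at all points, so does its conclusion.
\end{definition}

Each of our languages has a translation $\phi\mapsto\phi^*$ into $\M$. For $\Ku$ and $\Su$, replace $\forall$ by $\at\Box$. For $\KBt$, replace $\Box$ by $\blacksquare$. For $\Co$ and $\Em$, leave $\land,\lor,\bot$ unchanged and put
\[
p^*=\Box p,\qquad (\phi\to\psi)^*=\Box(\phi^*\to\psi^*),\qquad (\rej\phi)^*=\neg\at\phi^*.
\]

\begin{proposition}\label{prop:translation}
For each calculus $L$ of Definition~\ref{def:calculi} there is a calculus $L^*$ in $\M$, all of whose rules are valid, such that every Frege proof of $\phi$ in $L$ of size $S$ yields a Frege proof of $\phi^*$ in $L^*$ of size $O(S^2)$.
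\end{proposition}

\begin{proof}
For the modal calculi, let $L^*$ consist of the translated rules. Those of $\Ku$ and $\Su$ are valid because $\le$ is a partial order and $\at\Box\phi$ says that $\phi$ holds at all points. The operator $\blacksquare$ is the box of the relation ``$w\le w'$ or $w'=o$''. In this relation every point reaches every point in two steps, through $o$, so the translated rules of $\KBt$ are valid too.

For $\Co$ and $\Em$, let $L^*$ contain the valid axioms $\bot\to\Box\bot$, $\Box p\to\Box\Box p$ and $\neg\at p\to\Box\neg\at p$. For $\circ\in\{\land,\lor\}$, let it contain the valid rule that infers $(p\circ q)\to\Box(p\circ q)$ from $p\to\Box p$ and $q\to\Box q$. These derive $\chi^*\to\Box\chi^*$ for all subformulas $\chi$ of the given proof, in total size $O(S^2)$.

For each rule of $L$, add to $L^*$ its translation with the atoms left unboxed, together with an extra premise $p\to\Box p$ for each of its atoms $p$. These rules derive the translated lines. When the extra premises hold everywhere, the translation expresses Kripke forcing on a rooted poset, with $\rej\phi$ forced iff $o$ does not force $\phi$. The rules of $\Int$ are sound for this semantics. The two axioms for $\rej$ hold because a formula forced at $o$ is forced everywhere, and because $\rej\phi$ has the same value at all points. Finally, if $o$ forces $p\lor q$ but not $p$, then $q$ is forced everywhere, which gives the rule for $\rej$.
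\end{proof}

\section{Bilateral bases for Frege proofs}

\subsection{Basic definitions}

Fix an integer $\ell\ge2$, and put $k=\ell^2+1$ and $n=4\ell^5$. We use atoms $r_{i,a}$ and $s_{a,h}$, where $i\in[k]$, $a\in[n]$ and $h\in[\ell^2]$. The failure of $r_{i,a}$ means that $a$ is the $i$th vertex of a clique, and $s_{a,h}$ means that $a$ has colour $h$.

\begin{definition}[Hard formulas]
With $i,j$ ranging over $[k]$ and $a,b$ over $[n]$, put
\begin{align*}
D_{ab}&=\neg\bigvee_h(s_{a,h}\land s_{b,h}), & T&=\bigwedge_a\bigvee_h s_{a,h},\\
A(r;D)&=\bigwedge_{i<j}\bigwedge_{a,b}(r_{i,a}\lor r_{j,b}\lor D_{ab}), & Y(r)&=\bigvee_i\bigwedge_a r_{i,a}.
\end{align*}
The case $a=b$ is included. Writing $A(r;\Box D)$ for the result of replacing each $D_{ab}$ by $\Box D_{ab}$, we define
\[
\theta_\ell\;=\;A(r;D)\to Y(r)\lor\neg T,\qquad\qquad
\mu_\ell\;=\;A(r;\Box D)\to Y(r)\lor\Box\neg T.
\]
\end{definition}

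The formula $\theta_\ell$ is used for $\Co$ and $\Em$, and $\mu_\ell$ for the modal calculi. Both have size $O(\ell^{16})$. Both say that if a clique on $k$ vertices is chosen at one state, then no later state colours it properly with $k-1$ colours. Neither contains $\rej$ or $\forall$.

A \emph{colouring} is a function $\gamma\colon[n]\to[\ell^2]$. A \emph{selection} is an injective function $\kappa\colon[k]\to[n]$. Both kinds of object carry the uniform probability distribution. A \emph{core} is a set $X\subseteq[n]$ with $|X|\le\ell$, so there are at most $(n+1)^\ell$ cores. A formula of $\M$ is \emph{plain} if it contains neither $\at$ nor $\blacksquare$.

\begin{definition}[Atomic rules]
For each plain formula $\phi$ there is a \emph{colouring rule} $X\Rightarrow\phi$ for every core $X$, and one \emph{selection rule} $\star\Rightarrow\phi$. The formula $\phi$ is the rule's \emph{conclusion}.
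\end{definition}

As in a simulation base, the conclusion is treated as an unanalysed atom. The rule $X\Rightarrow\phi$ claims that $\phi$ holds under all colourings that are injective on $X$. The rule $\star\Rightarrow\phi$ claims that $\phi$ holds under all selections.

\begin{definition}[Bilateral bases]
Let $\Phi$ be a finite set of plain formulas closed under subformulas. A \emph{base over $\Phi$} is a partition $\B=(\B^+,\B^-)$ of the atomic rules with conclusion in $\Phi$ into \emph{proved} and \emph{refuted} rules. A base $\C$ over $\Phi'\supseteq\Phi$ is an \emph{extension} of $\B$ if $\C^+\supseteq\B^+$ and $\C^-\supseteq\B^-$.
\end{definition}

\begin{definition}[Support]\label{def:support}
Let $w$ be a colouring, a selection or the root $o$, and let $\B$ be a base over $\Phi$. The relation $w\Vdash_\B\phi$ is defined for $\phi\in\Phi$ as follows.
\begin{description}
\item[(At)] A colouring $\gamma$ supports every $r_{i,a}$, and supports $s_{a,h}$ iff $\gamma(a)=h$. A selection $\kappa$ supports $r_{i,a}$ iff $\kappa(i)\ne a$. No other atom is supported anywhere, and in particular $o$ supports no atom.
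\item[(Bool)] The classical connectives and the constants are evaluated by their truth tables.
\item[($\Box\gamma$)] $\gamma\Vdash_\B\Box\phi$ iff $\gamma\Vdash_\B\phi$.
\item[($\Box\kappa$)] $\kappa\Vdash_\B\Box\phi$ iff $\kappa\Vdash_\B\phi$ and $X\Rightarrow\phi$ is proved for some core $X\subseteq\operatorname{im}\kappa$.
\item[($\Box o$)] $o\Vdash_\B\Box\phi$ iff $o\Vdash_\B\phi$ and both $\emptyset\Rightarrow\phi$ and $\star\Rightarrow\phi$ are proved.
\end{description}
\end{definition}

A \emph{counterexample} to $X\Rightarrow\phi$ is a colouring that is injective on $X$ and does not support $\phi$. A counterexample to $\star\Rightarrow\phi$ is a selection that does not support $\phi$. A colouring or selection \emph{survives} in $\B$ if it is not a counterexample to any proved rule.

\begin{definition}[Coherence]
For $\delta,\varepsilon>0$, a base is \emph{$(\delta,\varepsilon)$-coherent} if the following hold.
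\begin{enumerate}
\item The surviving colourings have probability at least $\frac12+\delta$, and the surviving counterexamples to each refuted colouring rule have probability at least $\delta$.
\item The surviving selections have probability at least $\frac12+\varepsilon$, and the surviving counterexamples to each refuted selection rule have probability at least $\varepsilon$.
\end{enumerate}
\end{definition}

The base over the empty set is $(\frac12,\frac12)$-coherent. Formulas that are not plain are interpreted by letting the root decide how they are to be simplified.

\begin{definition}[Reducts]
Let $\B$ be a base over $\Phi$. The \emph{reduct} $\phi^\B$ is a plain formula, defined by a partial recursion on $\phi$. It leaves atoms and constants unchanged and commutes with the classical connectives and with $\Box$. If $\psi^\B$ is defined and belongs to $\Phi$, then
\[
(\at\psi)^\B=\begin{cases}\top&\text{if }o\Vdash_\B\psi^\B,\\ \bot&\text{otherwise,}\end{cases}
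\qquad\quad
(\blacksquare\psi)^\B=\begin{cases}\Box\psi^\B&\text{if }o\Vdash_\B\psi^\B,\\ \bot&\text{otherwise.}\end{cases}
\]
The base \emph{simulates} $\phi$ if the reducts of all subformulas of $\phi$, including $\phi$ itself, are defined and belong to $\Phi$.
\end{definition}

A reduct is never larger than the formula it comes from.

\subsection{Basic lemmata}

\begin{lemma}[Monotonicity]\label{lem:mono}
Let $\C$ extend a base $\B$ over $\Phi$. Then $w\Vdash_\B\phi$ iff $w\Vdash_\C\phi$, for every $w$ and every $\phi\in\Phi$. Hence the rules of $\B$ have the same counterexamples in $\C$, and every formula simulated by $\B$ is simulated by $\C$ with the same reduct.
\end{lemma}

\begin{proof}
The clauses for $\phi$ consult only rules whose conclusions are subformulas of $\phi$. Each of these is proved or refuted in $\B$, and has the same status in $\C$. The claim about reducts follows by induction on the formula.
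\end{proof}

\begin{lemma}[Extension]\label{lem:extension}
Let $\B$ be a $(\delta,\varepsilon)$-coherent base over $\Phi$. Let $\Phi'\supseteq\Phi$ be a set of plain formulas closed under subformulas, and let $M$ be an integer with $|\Phi'\setminus\Phi|<M$. Then $\B$ has a $(\delta',\varepsilon')$-coherent extension over $\Phi'$, where
\[
\delta'=\frac{\delta}{M(n+1)^\ell},\qquad \varepsilon'=\frac{\varepsilon}{M}.
\]
\end{lemma}

\begin{proof}
We first decide the new colouring rules, whose counterexamples do not depend on the base. As long as some undecided new rule has surviving counterexamples of probability less than $\delta'$, declare it proved, so that those counterexamples cease to survive. When no such rule is left, declare the remaining ones refuted.

There are at most $M(n+1)^\ell-1$ new colouring rules, so the colourings lost have probability at most $\delta-\delta'$. Thus the survivors have probability at least $\frac12+\delta'$, and each previously refuted rule keeps surviving counterexamples of probability at least $\delta'$. The newly refuted rules have this property by construction.

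Support at selections is now determined for all of $\Phi'$, and it is unchanged on $\Phi$. Apply the same procedure to the at most $M-1$ new selection rules, with threshold $\varepsilon'$.
\end{proof}

The next lemma is the only place where it matters that the lines of a proof are formulas without abbreviations.

\begin{lemma}[Simulation]\label{lem:simulation}
Let $d\ge0$ be an integer. Let $\Sigma$ be a set of at most $2^d$ formulas of $\M$, each of size at most $2^d$, and suppose that $\Sigma$ is closed under subformulas. Put $M=2^{3d+2}$. Then some base simulates every member of $\Sigma$ and is $(\delta,\varepsilon)$-coherent for
\[
\delta=\tfrac12\bigl(M(n+1)^\ell\bigr)^{-(d+1)},\qquad \varepsilon=\tfrac12M^{-(d+1)}.
\]
\end{lemma}

\begin{proof}
We start from the empty base and apply Lemma~\ref{lem:extension} once for each $j=0,\dots,d$. After step $j$ the base will simulate all members of $\Sigma$ of size at most $2^j$.

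Suppose that $\B$ simulates those of size at most $2^{j-1}$, which for $j=0$ is vacuous. Let $\phi\in\Sigma$ have size at most $2^j$. Call an occurrence of a subformula in $\phi$ \emph{large} if its size exceeds $2^{j-1}$. Two large occurrences cannot be disjoint, so the large occurrences are nested. A \emph{candidate} for $\phi$ is any plain formula obtained by the following steps.
\begin{enumerate}
\item Either do nothing, or replace one large occurrence by $\top$ or by $\bot$.
\item Replace by $\Box$ every remaining $\blacksquare$ that heads a large occurrence.
\item Replace the remaining maximal occurrences that are not large by their reducts in $\B$.
\end{enumerate}
If an $\at$ is left over, the result is not plain and is discarded. There are at most $2\cdot2^d+1\le3\cdot2^d$ candidates for $\phi$, each of size at most $2^d$. The subformulas of all candidates, for all such $\phi$, therefore number at most $3\cdot2^{3d}<M$. Add them by Lemma~\ref{lem:extension}, and call the resulting base $\C$.

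We show that $\C$ simulates each such $\phi$, by induction on its size. The proper subformulas of $\phi$ are simulated, so $\phi^\C$ is defined, and it suffices to show that it is a candidate. Consider the large occurrences of the form $\at\psi$ or $\blacksquare\psi$ whose reduct in $\C$ is a constant. In step 1, replace the outermost of them by that constant, or do nothing if there is none. No remaining large occurrence is headed by $\at$, and each remaining large $\blacksquare\psi$ has reduct $\Box\psi^\C$, as in step 2. The occurrences that are not large have the same reducts in $\B$ and $\C$ by Lemma~\ref{lem:mono}, as in step 3. So this candidate is $\phi^\C$.
\end{proof}

Let $\B$ simulate all members of $\Sigma$, and fix an integer $c\ge1$. A \emph{minimal core} for $\phi\in\Sigma$ is a core $X$ that is minimal under inclusion among those for which $X\Rightarrow\phi^\B$ is proved. A selection is \emph{$c$-wide} if its image includes a minimal core with more than $\ell/c$ elements, for some $\phi\in\Sigma$.

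We use the sunflower lemma \cite{ER}: any family of more than $j!(m-1)^j$ sets of size $j$ contains $m$ distinct sets whose pairwise intersections all equal one set, called the kernel.

\begin{lemma}[Width]\label{lem:width}
If $\B$ is $(\delta,\varepsilon)$-coherent and $\delta>2^{-\ell^2}$, then the $c$-wide selections have probability at most $|\Sigma|\cdot2^{1-\ell/c}$.
\end{lemma}

\begin{proof}
Fix $\phi\in\Sigma$ and $1\le j\le\ell$, and put $m=\ell^2$. Suppose that minimal cores $X_1,\dots,X_m$ for $\phi$, all of size $j$, form a sunflower with kernel $X_0$. The kernel is a proper subset of $X_1$, so $X_0\Rightarrow\phi^\B$ is refuted. A surviving counterexample to this rule is injective on $X_0$. It is not injective on any of $X_1,\dots,X_m$, since otherwise it would be a counterexample to a proved rule.

Condition on any injective assignment of colours to $X_0$. The $m$ events ``not injective on $X_i$'' are then independent, and each has probability at most $\binom{\ell}{2}/\ell^2<\frac12$. So the surviving counterexamples have probability at most $2^{-m}<\delta$, contrary to coherence.

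It follows that $\phi$ has at most $j!(m-1)^j\le\ell^{3j}$ minimal cores of size $j$. The image of a random selection includes a given set of size $j$ with probability at most $(k/n)^j$, and $\ell^3k/n\le\frac12$. Hence it includes a minimal core for $\phi$ of size $j$ with probability at most $2^{-j}$. Summing over $j>\ell/c$ and over $\phi\in\Sigma$ gives the result.
\end{proof}

\subsection{On the need for refutations}

It may help to say why a unilateral base would not serve. If a rule counted as refuted merely because it had not been proved, a later extension could prove it. Support at the root could then change, and with it the reducts of all formulas that look at the root. The new reducts would call for new rules, whose proofs would remove more colourings and selections, and nothing would stop this process before all of them had been removed.

A refutation backed by a margin prevents this. The price is that the margin shrinks with every extension, so only few extensions can be afforded. Lemma~\ref{lem:simulation} needs logarithmically many, because a formula has only one chain of large subformulas. Abbreviations remove this restriction, and the proofs of Section~\ref{sec:upper} exploit exactly that freedom.

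\subsection{Soundness}

Support in a base is not truth in a three-level model, as the next section will show. Nevertheless, it agrees with truth in some three-level model on any bounded number of formulas, and a single inference involves no more than that.

\begin{theorem}[Soundness]\label{thm:soundness}
Consider a calculus in $\M$ whose rules are valid and have at most $c$ subformulas each, counting premises and conclusion together. Let $\Sigma$ be the set of subformulas of a Frege proof in it. Let $\B$ be a $(\delta,\varepsilon)$-coherent base that simulates all members of $\Sigma$, and suppose that the $c$-wide selections have probability less than $\varepsilon$.

Let $W$ be the set of surviving colourings, and $U$ the set of surviving selections that are not $c$-wide. Then $U\neq\emptyset$, and the reduct of every line is supported at every point of $\{o\}\cup U\cup W$.
\end{theorem}

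\begin{proof}
By coherence $U$ is nonempty, and every refuted rule has a counterexample in $U\cup W$. No proved rule has one there. For $\psi\in\Sigma$ we write $w\Vdash\psi$ for $w\Vdash_\B\psi^\B$.

We argue by induction along the proof. Consider an application of a rule $\rho$ under a substitution $\sigma$, whose premises are supported at all points. Let $\Psi$ be the set of formulas $\sigma\chi$, where $\chi$ is a subformula of $\rho$. Then $\Psi\subseteq\Sigma$ and $|\Psi|\le c$.

For $\kappa\in U$, let $\Psi_\kappa$ be the set of those $\psi\in\Psi$ for which $X\Rightarrow\psi^\B$ is proved for some $X\subseteq\operatorname{im}\kappa$. For each $\psi\in\Psi_\kappa$ choose a minimal core contained in $\operatorname{im}\kappa$, and let $X_\kappa$ be the union of the chosen cores. As $\kappa$ is not $c$-wide, $|X_\kappa|\le\ell$, so $X_\kappa$ is a core. Define a three-level model on $\{o\}\cup U\cup W$ by
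\[
\kappa R\gamma\ \text{ iff }\ \gamma\text{ is injective on }X_\kappa,
\qquad\quad
w\vDash p\ \text{ iff }\ w\Vdash\sigma p,
\]
for the atoms $p$ of $\rho$. We claim that, for all $\psi\in\Psi$ such that $\Box\psi^\B$ is in the domain of $\B$,
\begin{equation}\label{eq:box}
w\Vdash_\B\Box\psi^\B\quad\text{iff}\quad w'\Vdash\psi\text{ for all }w'\ge w.
\end{equation}
\begin{enumerate}
\item $(w\in W)$. The only point above $w$ is $w$, so this is clause ($\Box\gamma$).
\item $(w=\kappa\in U)$. By clause ($\Box\kappa$) it suffices to show that $\psi\in\Psi_\kappa$ iff all $R$-successors of $\kappa$ support $\psi^\B$. If $\psi\in\Psi_\kappa$, every $R$-successor survives and is injective on the core chosen for $\psi$, so it supports $\psi^\B$. If $\psi\notin\Psi_\kappa$, the rule $X_\kappa\Rightarrow\psi^\B$ is refuted. It has a counterexample in $W$, which is an $R$-successor of $\kappa$ that does not support $\psi^\B$.
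\item $(w=o)$. The rule $\emptyset\Rightarrow\psi^\B$ is proved iff all members of $W$ support $\psi^\B$. The rule $\star\Rightarrow\psi^\B$ is proved iff all members of $U$ do. Now use clause ($\Box o$).
\end{enumerate}

By induction on the subformulas $\chi$ of $\rho$ we obtain that $w\vDash\chi$ iff $w\Vdash\sigma\chi$. The cases of atoms and classical connectives are immediate. The case of $\Box$ is \eqref{eq:box}, and that of $\at$ is the definition of reduct. For $\blacksquare\chi$, both sides are false if $o\nVdash\sigma\chi$. Otherwise the reduct of $\sigma\blacksquare\chi$ is $\Box(\sigma\chi)^\B$, and \eqref{eq:box} applies.

So the premises of $\rho$ hold at all points of the model. Since $\rho$ is valid its conclusion does too, and the corresponding line is supported at all points.
\end{proof}

\subsection{The lower bound}

Let $\mu_\ell^\blacksquare$ be $\mu_\ell$ with $\blacksquare$ in place of $\Box$. The translations of the hard formulas into $\M$ are $\mu_\ell$, $\mu_\ell^\blacksquare$ and $\theta_\ell^*$.

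\begin{lemma}\label{lem:failure}
Let $\phi$ be one of $\mu_\ell$, $\mu_\ell^\blacksquare$ and $\theta_\ell^*$. If a $(\delta,\varepsilon)$-coherent base $\B$ simulates $\phi$, then no selection supports $\phi^\B$.
\end{lemma}

\begin{proof}
We use two facts about formulas $\psi$ in the domain of $\B$.
\begin{enumerate}
\item[(i)] A rule with conclusion $\psi$ that has no counterexample is proved, since refuted rules have counterexamples.
\item[(ii)] If no colouring supports $\psi$, then no rule $X\Rightarrow\psi$ is proved. Indeed, more than half of the colourings are injective on $X$ and more than half survive, so the rule has a surviving counterexample.
\end{enumerate}

Let $\kappa$ be a selection, and take first $\phi=\mu_\ell$, which is its own reduct. Since $\kappa$ supports no $r_{i,\kappa(i)}$, it does not support $Y(r)$. Every colouring supports $T$, so by (ii) $\kappa$ does not support $\Box\neg T$. Now consider a conjunct $r_{i,a}\lor r_{j,b}\lor\Box D_{ab}$ whose first two disjuncts fail at $\kappa$. Then $a=\kappa(i)$ and $b=\kappa(j)$, so $a\neq b$. The rule $\{a,b\}\Rightarrow D_{ab}$ has no counterexample and is proved by (i). Moreover $\kappa$ supports $D_{ab}$, as it supports no $s$-atom. Hence $\kappa$ supports $\Box D_{ab}$. Thus $\kappa$ supports the antecedent of $\mu_\ell$ but not its consequent.

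The root supports each $D_{ab}$ and $\neg T$. So the reduct of $\mu_\ell^\blacksquare$ is $\mu_\ell$, and the same argument applies.

The formula $\theta_\ell^*$ is plain. It differs from $\Box\mu_\ell$ only in that its atoms are boxed and its negations are written as implications into $\bot$. These changes have no effect at colourings. At $\kappa$ the formula $\Box s_{a,h}$ fails, as $s_{a,h}$ does. By (i) the rule $\emptyset\Rightarrow r_{i,a}$ is proved, so $\Box r_{i,a}$ has the same value at $\kappa$ as $r_{i,a}$. The argument for $\mu_\ell$ therefore shows that $\kappa$ fails to support the implication under the outermost box. By clause ($\Box\kappa$) it fails to support $\theta_\ell^*$.
\end{proof}

\begin{theorem}[Lower bound]\label{thm:lower}
In any calculus in $\M$ whose rules are valid, every Frege proof of $\mu_\ell$, $\mu_\ell^\blacksquare$ or $\theta_\ell^*$ has size $2^{\Omega(\sqrt{\ell})}$.
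\end{theorem}

\begin{proof}
Let $c$ bound the number of subformulas of a rule. Let $\ell$ be large, and put
\[
d=\Bigl\lfloor\tfrac12\sqrt{\ell/c}\Bigr\rfloor-1.
\]
Suppose that one of the three formulas has a proof of size at most $2^d$, and let $\Sigma$ be the set of subformulas of this proof. Lemma~\ref{lem:simulation} gives a $(\delta,\varepsilon)$-coherent base simulating all members of $\Sigma$, where
\begin{align*}
\log_2(1/\delta)&=1+(d+1)\bigl(3d+2+\ell\log_2(n+1)\bigr),\\
\log_2(1/\varepsilon)&=1+(d+1)(3d+2).
\end{align*}
The first quantity is $O(\ell^{3/2}\log\ell)$, so $\delta>2^{-\ell^2}$ for large $\ell$. By Lemma~\ref{lem:width}, the $c$-wide selections have probability at most $2^{d+1-\ell/c}$. This is less than $\varepsilon$ exactly when $3(d+1)^2+1<\ell/c$, which holds for $\ell>4c$ because $(d+1)^2\le\ell/(4c)$.

By Theorem~\ref{thm:soundness}, some selection supports the reduct of the last line. This contradicts Lemma~\ref{lem:failure}.
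\end{proof}

\subsection{The upper bound}\label{sec:upper}

Throughout this section, \emph{short} means of size $\ell^{O(1)}$. We use Buss's theorem \cite{Bus} that the pigeonhole principle
\[
\neg\Bigl(\bigwedge_{i\in[k]}\bigvee_{h\in[k-1]}P_{i,h}\ \land\ \bigwedge_{i<j}\bigwedge_{h\in[k-1]}\neg(P_{i,h}\land P_{j,h})\Bigr)
\]
has classical Frege proofs of size $k^{O(1)}$.

\begin{lemma}\label{lem:php}
The formula $A(r;D)\land\neg Y(r)\to\neg T$ has short Frege proofs in classical logic and in $\Int$.
\end{lemma}

\begin{proof}
Put $P_{i,h}=\bigvee_a(\neg r_{i,a}\land s_{a,h})$. Classically, $\neg Y(r)$ and $T$ give $\bigvee_hP_{i,h}$ for each $i$. For $i<j$, the formula $A(r;D)$ gives $\neg(P_{i,h}\land P_{j,h})$, by cases on the two vertices involved. These derivations are short, so Buss's theorem yields a short classical proof of $\neg(A(r;D)\land\neg Y(r)\land T)$.

Prefixing $\neg\neg$ to each line turns each classical inference into an instance of a fixed rule derivable in $\Int$, as in Glivenko's theorem. Since the last line is a negation, we obtain a short proof of it in $\Int$, and the stated formula follows.
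\end{proof}

Enumerate the atoms $r_{i,a}$ as $x_1,\dots,x_N$, where $N=kn$. Given formulas $\beta_1,\dots,\beta_N$, write $A(\beta;D)$ and $Y(\beta)$ for the results of substituting each $\beta_t$ for $x_t$. The plan is to find formulas $\beta_t$ that carry the values of the $x_t$ to later states, one atom at a time.

\begin{theorem}[Upper bound]\label{thm:upper}
The formula $\theta_\ell$ has short extended Frege proofs in $\Co$ and $\Em$. The formula $\mu_\ell$ has short extended Frege proofs in $\Ku$, $\Su$ and $\KBt$.
\end{theorem}

\begin{proof}
\textbf{Case 1.} The calculi $\Co$ and $\Em$. Taking $q=\bot$ in the rule for $\rej$ shows that $\neg\rej\chi$ can be inferred from $\chi$. Introduce atoms $f_t$ and $g_t$ by the extension axioms
\begin{align*}
f_0&\leftrightarrow A(r;D), & f_t&\leftrightarrow f_{t-1}\land\bigl((x_t\land\beta_t)\lor\neg\beta_t\bigr),\\
g_0&\leftrightarrow Y(r)\lor\neg T, & g_t&\leftrightarrow g_{t-1}\lor(x_t\land\neg\beta_t),
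\end{align*}
for $1\le t\le N$. Here $\chi_t$ is the formula $f_{t-1}\land x_t\to g_{t-1}$ and $\beta_t$ is $\rej\chi_t$. Both have constant size.

We first derive $f_N\to g_N$, reasoning in $\Int$. Assume $f_N$. This gives $A(r;D)$ and, for each $t$, the formulas
\[
\beta_t\lor\neg\beta_t,\qquad \beta_t\to x_t,\qquad x_t\to\beta_t\lor g_N.
\]
By the third of these, applied to one conjunct of $A(r;D)$ at a time, we get $A(\beta;D)\lor g_N$. By the first, applied along the construction of $Y$, we get $Y(\beta)\lor\neg Y(\beta)$. If $Y(\beta)$, then $Y(r)$ by the second. If $A(\beta;D)$ and $\neg Y(\beta)$, then $\neg T$ by a substitution instance of the proof in Lemma~\ref{lem:php}. In both cases we have $g_0$, and hence $g_N$. The whole derivation is short.

Next, from the line $f_t\to g_t$ we derive $f_{t-1}\to g_{t-1}$ in constant size. Assume $f_{t-1}\land x_t$, and use the axiom $\chi_t\lor\beta_t$. If $\chi_t$, then $g_{t-1}$. If $\beta_t$, then $f_t$ and hence $g_t$, and as $\neg\beta_t$ is excluded we again have $g_{t-1}$. This proves $\chi_t$ with no open assumptions, so we may infer $\neg\beta_t$. Now $f_{t-1}$ implies $f_t$, hence $g_t$, hence $g_{t-1}\lor x_t$. By $\chi_t$ it implies $g_{t-1}$.

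After $N$ such steps we have $f_0\to g_0$, from which $\theta_\ell$ follows.

\medskip
\noindent\textbf{Case 2.} The modal calculi. Let $\E$ be $\neg\forall\neg$ in $\Ku$ and $\Su$, and $\Diamond\Diamond$ in $\KBt$. In each calculus $p\to\Box\E p$ is derivable, and $\neg\E\chi$ can be inferred from $\neg\chi$. Introduce atoms $e_t$ by
\[
e_0\leftrightarrow\neg\mu_\ell,\qquad
e_t\leftrightarrow e_{t-1}\land(x_t\to\Box\beta_t)\land(\neg x_t\to\Box\neg\beta_t),
\]
for $1\le t\le N$, where $\beta_t$ is now $\E(e_{t-1}\land x_t)$.

We first derive $\neg e_N$. Assume $e_N$. This gives $A(r;\Box D)$, $\neg Y(r)$ and $\neg\Box\neg T$, together with $x_t\to\Box\beta_t$ and $\neg x_t\to\Box\neg\beta_t$ for all $t$. Each conjunct of $A(r;\Box D)$ then implies the box of the corresponding conjunct of $A(\beta;D)$, so $\Box A(\beta;D)$ holds. By $\neg Y(r)$, for each $i$ some $r_{i,a}$ fails, and cases on $a$ yield the box of the negation of the $i$th disjunct of $Y(\beta)$. So $\Box\neg Y(\beta)$ holds. Lemma~\ref{lem:php}, instantiated and necessitated, now gives $\Box\neg T$, a contradiction. The whole derivation is short.

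Next, from the line $\neg e_t$ we derive $\neg e_{t-1}$ in constant size. We have $e_{t-1}\land x_t\to\Box\beta_t$, so $e_{t-1}\land x_t$ implies $e_t$. This proves $\neg(e_{t-1}\land x_t)$, from which we infer $\neg\beta_t$ and then $\Box\neg\beta_t$. Now $e_{t-1}$ implies both $\neg x_t$ and $\Box\neg\beta_t$, hence $e_t$. So $\neg e_{t-1}$.

After $N$ such steps we have $\neg e_0$, from which $\mu_\ell$ follows.
\end{proof}

\subsection{The separation}

\begin{theorem}[Separation]\label{thm:separation}
Let $L$ be any of $\Co$, $\Em$, $\Ku$, $\Su$ and $\KBt$. There is a sequence of theorems of $L$, the $\ell$th of size $O(\ell^{16})$, that have extended Frege proofs of size $\ell^{O(1)}$ and whose Frege proofs all have size $2^{\Omega(\sqrt{\ell})}$.
\end{theorem}

\begin{proof}
Take $\theta_\ell$ for $\Co$ and $\Em$, and $\mu_\ell$ for the others. The upper bound is Theorem~\ref{thm:upper}. By Proposition~\ref{prop:translation}, a Frege proof of size $S$ yields a proof of $\theta_\ell^*$, $\mu_\ell$ or $\mu_\ell^\blacksquare$ of size $O(S^2)$ in a fixed calculus with valid rules. Theorem~\ref{thm:lower} then gives $S=2^{\Omega(\sqrt{\ell})}$.
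\end{proof}

The same proof applies to every calculus obtained from one of the five by adding finitely many rules that are sound for three-level models, read as in Proposition~\ref{prop:translation}. In particular it applies to every finitely axiomatized logic between $\Ku$ and $\Su$, and to $\KBt$ with the reflexivity axiom.

\section{Conclusion}

When a logic can reject a formula, a proof can define new formulas by reference to the failure of earlier ones. With abbreviations this can be iterated polynomially many times, which is enough to carry a whole clique from one state to another. Without abbreviations only logarithmically many rounds are available, and a bilateral base can answer all of them, because its refutations persist under extension just as its proofs do. The result is an unconditional exponential separation of Frege from extended Frege systems for constructive, bimodal and unimodal logics.

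The argument does not settle the question for classical logic, nor for $\Int$, $\mathsf{K}$ or $\mathsf{S4}$, which lack the connective used in the upper bound. It also leaves open $\mathsf{KB}$ and Rauszer's full logic with co-implication. The upper bound holds for those two, but there a state receives more than one bit of information from its predecessors at each step, and Lemma~\ref{lem:simulation} no longer applies. They are the natural next cases for a bilateral treatment.

\end{document}
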